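\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\lodd}{\ell^{\mathrm{odd}}_w}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem*{mainthm}{Main theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Infinite word width for anisotropic groups\\ over rational function fields}
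\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Waring problem for semisimple algebraic groups over arbitrary fields has a negative answer. For the compact form of every Dynkin type there are words of infinite width over a purely transcendental field. In the simply connected groups of types $A$ and $C$ this happens for the commutator itself: the generic product of $g$ commutators is not a product of fewer. In particular, the group of norm one Hamilton quaternions over $\QQ(t_1,t_2,\ldots)$ has infinite commutator width. The obstruction is a space of mod $2$ homology classes of a loop group, which survives the resolution of indeterminacies of rational maps.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple algebraic group over a field $k$, and let $w$ be a non-trivial element of the free group $F_m$. Substitution defines the \textbf{word map}
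\[ w\colon G^m\to G.\]
Given a field $K\supseteq k$, the \textbf{length} of $c\in G(K)$ is the least $h$ such that
\begin{equation}\label{eq:length}
c=w(b_1)^{\pm1}\cdots w(b_h)^{\pm1},\qquad b_1,\ldots,b_h\in G(K)^m.
\end{equation}
The elements of finite length form the verbal subgroup, and the supremum of their lengths is the \textbf{width} of $w$ in $G(K)$. For $w=[x,y]$ one speaks of commutator length and commutator width.

Bounding the width is known as the Waring problem for groups; see the survey \cite{GKP}. Over an algebraically closed field the commutator width is one by Ree \cite{Ree}, and every word has width at most two, because word maps are dominant by Borel \cite{Borel}. For $G$ split, simple and simply connected, uniform bounds hold over all infinite fields. Indeed, a non-central element is a single commutator by Ellers and Gordeev \cite{EG}, and it is a product of four values of any non-trivial word by Hui, Larsen and Shalev \cite{HLS}; see also \cite{EgG}.

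These results for split groups depend on unipotent elements, and much less is known when $G$ is anisotropic. Every element of a compact connected semisimple Lie group is a commutator \cite{Goto}. The width of any word in such a group is finite by compactness, although it is not bounded independently of the word \cite{Thom}. For the commutator subgroups of anisotropic groups over local and global fields we refer to \cite{PR}. Over general fields the basic question is the following.

\begin{ques}[Waring problem over arbitrary fields]\label{q:waring}
Is the width of $w$ in $G(K)$ always finite? Is at least the commutator width of $G(K)$ always finite?
\end{ques}

To our knowledge this was undecided even for the smallest anisotropic groups, namely the groups $\SL_1(D)$ of norm one elements in a quaternion algebra $D$. We answer both parts in the negative. Put $K_n=k(t_1,\ldots,t_n)$ and $K_\infty=\bigcup_nK_n$, and denote by $\gamma_1F_m=F_m,\ \gamma_2F_m=[F_m,F_m],\ldots$ the lower central series.

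\begin{mainthm}
Let $k$ be a subfield of $\RR$, and let $G\neq1$ be a connected semisimple $k$-group with $G(\RR)$ compact. Let $w\in F_m$ be a non-trivial word. Suppose that one of the following conditions holds:
\begin{itemize}
\item[\textup{(A)}] $w\in\gamma_rF_m$, where $r=m\dim G+1$;
\item[\textup{(B)}] $G(\RR)$ is isomorphic to $\SU(N)$ or $\Sp(N)$, and $w\in[F_m,F_m]$;
\item[\textup{(C)}] $G(\RR)$ is isomorphic to $\SU(2)$, and every variable has even exponent sum in $w$.
\end{itemize}
Then:
\begin{enumerate}
\item there is a constant $C$ such that the width of $w$ in $G(K_n)$ is at least $\lfloor n/C\rfloor$ for all $n$, and the width of $w$ in $G(K_\infty)$ is infinite;
\item the width of $w$ in $G(E)$ is also unbounded as $E$ runs over the finitely generated extensions of $k$ in which $-1$ is a sum of squares;
\item for $G$ as in \textup{(B)} and all $g\geq1$, the generic product of $g$ commutators
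\[ [a_1,b_1]\cdots[a_g,b_g]\in G\big(k(G^{2g})\big)\]
has commutator length exactly $g$.
\end{enumerate}
\end{mainthm}

\begin{proof}[Proof of the Main theorem]
Statement 3 is Theorem \ref{thm:generic}, and statement 1 is Theorem \ref{thm:words}. Both are proved in a form that allows extensions of odd degree. Statement 2 follows from this stronger form and Proposition \ref{prop:nonreal}.
\end{proof}

The variety $\SL_1(D)$ is a three-dimensional quadric with a rational point, so it is rational. Theorem \ref{thm:generic} and Lemma \ref{lem:transc} therefore give the following explicit bound.

\begin{cor}
The group of norm one Hamilton quaternions with coefficients in $\QQ(t_1,\ldots,t_n)$, or in $\RR(t_1,\ldots,t_n)$, has commutator width at least $\lfloor n/6\rfloor$.
\end{cor}

By contrast, a norm one element of a quaternion division algebra $D$ is always a single commutator in $D^\times$, by Hilbert's Theorem 90 and the Skolem--Noether theorem.

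The Main theorem leaves some cases open. We do not know whether the width is finite over $K_n$ for a fixed $n$, or over every field containing $\sqrt{-1}$. Outside types $A$ and $C$ we do not decide the case of the word $[x,y]$.

\medskip
\textbf{Representation varieties and loop groups.} For a compact simply connected Lie group $H$, the fibre over $1$ of the product of $g$ commutators $H^{2g}\to H$ is the representation variety of the surface group of genus $g$. The homotopy fibre is the classifying space of the based gauge group, and it contains the loop group $\Omega H$. The comparison of these two spaces goes back to Atiyah and Bott \cite{AB}. We consider the classes of $H_*(\Omega H,\FF_2)$ that can be moved into the actual fibre. For $H=\SU(N)$ their top degree is finite and increases strictly with $g$.

A shorter expression \eqref{eq:length} over a function field is only a rational map, and it becomes continuous after blowing up. The main step, Theorem \ref{thm:odd}, says that blowing up does not destroy any of the classes just described.

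\medskip
\textbf{Related lower bounds.} Statement 3 is an analogue of Cassels' theorem that a generic sum of squares cannot be shortened in a real rational function field \cite{Cassels}. Over rings, unbounded commutator length has long been known: Dennis and Vaserstein \cite{DV} proved it for $\SL_n(\CC[t])$. Topological lower bounds were obtained by Dai, Lam and Peng \cite{DLP} for sums of squares in rings, and by Robert \cite{Robert} for sums of commutators in $C^*$-algebras. In those two settings the elements are continuous functions to begin with, so there are no indeterminacies to resolve.

\subsection{Outline of the paper}
\begin{itemize}
\item In Section \ref{sec:prelim} we collect facts on loop groups and Gysin maps, and we turn identities over function fields into identities of smooth maps.
\item In Section \ref{sec:real} we define realisable classes and prove their invariance under maps of odd degree.
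\item In Section \ref{sec:words} we study the realisable classes of word maps.
\item In Section \ref{sec:width} we deduce the lower bounds, and we explain the parity condition in (C).
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Homology and cohomology are taken with coefficients in $\FF_2$. Manifolds are smooth and without boundary. Varieties are integral and quasi-projective.

\subsection{Loop groups}
The letter $H$ always denotes a non-trivial compact, connected and simply connected Lie group, with a bi-invariant metric. Let $\Omega H$ be the group of continuous loops based at $1$, under pointwise multiplication. It is path connected. We write $R_H=H_*(\Omega H)$ for its Pontryagin ring.

\begin{thm}[Bott \cite{Bott56,Bott58}]\label{thm:bott}
The graded $\FF_2$-algebra $R_H$ is commutative, finitely generated, and of infinite dimension. For $H=\SU(N)$ it is a polynomial ring on generators of degrees $2,4,\ldots,2N-2$.
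\end{thm}

In particular $R_H$ contains a homogeneous element of positive degree that is not nilpotent. We denote by $\beta$ the generator of degree $2$ of $R_{\SU(N)}$. The standard inclusion $\SU(2)\subset\SU(N)$ is an isomorphism on $\pi_3$. By the Hurewicz theorem it sends $\beta$ to $\beta$.

\subsection{Gysin maps}
Let $\pi\colon X'\to X$ be a proper map between manifolds of the same dimension. Poincar\'e duality and push-forward in Borel--Moore homology define the \textbf{Gysin map}
\[\pi_!\colon H^d(X')\to H^d(X).\]
It satisfies $\pi_!(b\cdot\pi^*e)=\pi_!(b)\cdot e$, and it commutes with restriction to open subsets of $X$. We say that $\pi$ has \textbf{odd degree} if $\pi_!1=1$. When $\pi$ is smooth and $X$ is connected, this means that the fibre over a regular value has odd cardinality.

\subsection{Real points of resolutions}
From now on $k\subseteq\RR$, and $G$ is a non-trivial connected semisimple $k$-group with $G(\RR)$ compact. Then $G(\RR)$ is a maximal compact subgroup of $G(\CC)$, and hence it is connected.

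If $\cX$ is a smooth real variety, the real points of any dense Zariski open subset are dense in $\cX(\RR)$. This has the following consequence.

\begin{lem}\label{lem:compact}
Let $\cY$ be a real variety with $\cY(\RR)$ compact, and let $\overline{\cY}$ be a projective closure. Let $\cX$ be a smooth real variety, and let $\varphi\colon\cX\to\overline{\cY}$ be a morphism sending the generic point into $\cY$. Then $\varphi(\cX(\RR))\subseteq\cY(\RR)$.
\end{lem}
\begin{proof}
The set $\cY(\RR)$ is closed in $\overline{\cY}(\RR)$, and it contains the image of a dense subset of $\cX(\RR)$.
\end{proof}

\begin{lem}\label{lem:resolution}
Let $\cV$ be a smooth geometrically integral $k$-variety with $\cV(\RR)$ compact, and let $X$ be a connected component of $\cV(\RR)$. Let $c\colon\cV\to G$ and $v\colon G^M\to G$ be morphisms. Regard $c$ as an element of $G(k(\cV))$, and suppose that $c=v(b)$ for some $b\in G^M(L)$, where $L/k(\cV)$ is an extension of odd degree.

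Then there exist a compact connected manifold $X'$, a smooth map $\pi\colon X'\to X$ of odd degree, and a smooth map $\varphi\colon X'\to G(\RR)^M$, such that
\[c\circ\pi=v\circ\varphi.\]
\end{lem}
\begin{proof}
The algebra $L\otimes_{k(\cV)}\RR(\cV)$ is a product of fields, and one of them has odd degree over $\RR(\cV)$. So we may assume that $k=\RR$.

By Hironaka's theorem \cite{Hironaka}, the field $L$ has a smooth projective model $\cX$ on which the inclusion $\RR(\cV)\subseteq L$ and the point $b$ define morphisms $\pi$ and $\varphi$ to projective closures of $\cV$ and $G^M$. By Lemma \ref{lem:compact} they map $\cX(\RR)$ into $\cV(\RR)$ and $G(\RR)^M$. The identity $c\circ\pi=v\circ\varphi$ holds on a dense subset of $\cX(\RR)$, hence everywhere on it.

Over a dense open subset of $\cV$ the morphism $\pi$ is finite \'etale of odd degree. The non-real points of a real fibre come in conjugate pairs. Thus a general point of $X$ is a regular value with an odd number of real preimages. Some connected component $X'$ of $\cX(\RR)$ contains an odd number of them, and this component has the required properties.
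\end{proof}

\begin{lem}\label{lem:param}
For every $m\geq1$ there is a smooth $k$-rational variety $\cV$, with $\cV(\RR)$ compact and non-empty, and a dominant morphism $\rho\colon\cV\to G^m$.
\end{lem}
\begin{proof}
The group $G^m$ is unirational over $k$ by \cite[Theorem 18.2]{BorelLAG}. Resolving the indeterminacies of a dominant rational map from projective space, we obtain a dominant morphism from a smooth projective $k$-rational variety to a projective closure of $G^m$. Let $\cV$ be the preimage of $G^m$. It contains all the real points by Lemma \ref{lem:compact}.
\end{proof}

\section{Realisable classes}\label{sec:real}

In this section all maps to $H$ are continuous, and their domains are compact connected manifolds.

\subsection{Fibres and homotopy fibres}
The homotopy fibre of $f\colon X\to H$ is
\[ P_f=\{(x,\gamma)\mid x\in X,\ \gamma\colon[0,1]\to H,\ \gamma(0)=f(x),\ \gamma(1)=1\}.\]
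The projection $P_f\to X$ is the pullback of the path fibration of $H$. Since $H$ is simply connected, the homology of its fibres forms a constant local system. The group $\Omega H$ acts on $P_f$ by pointwise left multiplication, simply transitively on each fibre. As $P_f$ is path connected, all orbit maps are homotopic. They induce a canonical map
\[ i_f\colon R_H\to H_*(P_f).\]

Let $\varepsilon>0$ be smaller than the injectivity radius of $H$, and let $U_\varepsilon$ be the open ball of radius $\varepsilon$ centred at $1$. Set
\[ P_f^\varepsilon=\{(x,\gamma)\in P_f\mid \gamma([0,1])\subset U_\varepsilon\}.\]
Joining $f(x)$ to $1$ by the shortest geodesic gives a section
\begin{equation}\label{eq:section}
s_f\colon f^{-1}(U_\varepsilon)\to P_f^\varepsilon.
\end{equation}
It is a homotopy equivalence, because $U_\varepsilon$ is convex in exponential coordinates.

\begin{defn}
A class $a\in R_H$ is \textbf{realisable} for $f$ if $i_f(a)$ lies in the image of $H_*(P_f^\varepsilon)\to H_*(P_f)$ for all small $\varepsilon>0$. The realisable classes form a graded subspace $V(f)\subseteq R_H$.
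\end{defn}

Given $f\colon X\to H$ and $f'\colon X'\to H$, define $f\boxtimes f'\colon X\times X'\to H$ by $(x,x')\mapsto f(x)f'(x')$.

\begin{lem}\label{lem:formal}
The following inclusions hold:
\begin{enumerate}
\item $V(f\circ\varphi)\subseteq V(f)$ for any map $\varphi\colon X'\to X$;
\item $j_*V(f)\subseteq V(j\circ f)$ for any homomorphism of Lie groups $j\colon H\to H'$;
\item $V(f)\cdot V(f')\subseteq V(f\boxtimes f')$.
\end{enumerate}
\end{lem}
\begin{proof}
For the first two inclusions, use the maps of homotopy fibres $(x',\gamma)\mapsto(\varphi(x'),\gamma)$ and $(x,\gamma)\mapsto(x,j\circ\gamma)$. They are compatible with the orbit maps, and they send paths close to $1$ to paths close to $1$.

For the third, pointwise multiplication of paths defines a map
\begin{equation}\label{eq:mult}
P_f\times P_{f'}\to P_{f\boxtimes f'},
\end{equation}
which carries $P_f^{\varepsilon/2}\times P_{f'}^{\varepsilon/2}$ into $P^\varepsilon_{f\boxtimes f'}$. For $\omega,\omega'\in\Omega H$ we have
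\[(\omega\gamma)(\omega'\gamma')=\omega\,(\gamma\omega'\gamma^{-1})\,\gamma\gamma'.\]
Conjugation by $\gamma$ is homotopic to the identity of $\Omega H$, since $\gamma$ can be deformed to the constant path $1$ through paths with free endpoints. Therefore \eqref{eq:mult} sends $i_f(a)\times i_{f'}(a')$ to $i_{f\boxtimes f'}(aa')$.
\end{proof}

\subsection{Admissible maps}
\begin{defn}
The map $f$ is \textbf{admissible} if $i_f$ is injective.
\end{defn}
Equivalently, $H^*(P_f)\to H^*(\Omega H)$ is surjective. By the Leray--Hirsch theorem, this is also equivalent to the degeneration of the Serre spectral sequence of $P_f\to X$ at the second page. Admissibility depends only on the homotopy class of $f$. In particular, it is preserved when $f$ is multiplied by a constant element of $H$.

\begin{lem}\label{lem:bound}
If $f\colon X\to H$ is admissible, then $V(f)$ vanishes in degrees greater than $\dim X$.
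\end{lem}
\begin{proof}
By \eqref{eq:section}, the space $P_f^\varepsilon$ has the homology of an open subset of $X$. So a realisable class of degree greater than $\dim X$ lies in the kernel of $i_f$.
\end{proof}

\begin{lem}\label{lem:admissible}
The following maps are admissible:
\begin{enumerate}
\item null-homotopic maps;
\item the product $f\boxtimes f'$ of two admissible maps;
\item maps $S^3\to H$ whose class in $\pi_3(H)$ is divisible by $2$.
\end{enumerate}
\end{lem}
\begin{proof}
In the first case $P_f$ is fibre homotopy equivalent to $X\times\Omega H$.

In the second case \eqref{eq:mult} is a map of fibrations over $X\times X'$. On the homology of the fibres it is the multiplication $R_H\otimes R_H\to R_H$, so it is surjective on the second pages of the Serre spectral sequences. The spectral sequence of the source degenerates, and hence so does that of the target.

In the third case, the Wang sequence shows that $\ker i_f$ is the ideal generated by the image of $[f]$ under $\pi_3(H)=\pi_2(\Omega H)\to H_2(\Omega H)$. This image is zero, as the coefficients are $\FF_2$.
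\end{proof}

\subsection{Maps of odd degree}
Precomposition can only shrink $V(f)$, by Lemma \ref{lem:formal}. For a map of odd degree nothing is lost.

\begin{thm}[Invariance in odd degree]\label{thm:odd}
Let $f\colon X\to H$ be admissible, and let $\pi\colon X'\to X$ be a map of odd degree. Then $V(f\circ\pi)=V(f)$.
\end{thm}
\begin{proof}
Put $f'=f\circ\pi$, and let $a\in R_H$ be a class of degree $d$ that does not belong to $V(f')$. We have to show that $a\notin V(f)$. For some $\varepsilon$ there is a class $u'\in H^d(P_{f'})$ with
\[ u'|_{P_{f'}^\varepsilon}=0,\qquad\langle u',i_{f'}(a)\rangle=1.\]

Choose homogeneous classes $e_\nu\in H^*(P_f)$ whose restrictions form a basis of $H^*(\Omega H)$, and let $e'_\nu$ be their pullbacks to $P_{f'}$. By the Leray--Hirsch theorem we can write
\[u'=\sum_\nu b_\nu\, e'_\nu,\qquad b_\nu\in H^{d-\deg e_\nu}(X').\]
Define
\[u=\sum_\nu\pi_!(b_\nu)\,e_\nu\in H^d(P_f).\]
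Only the terms with $\deg e_\nu=d$ contribute to the restrictions of $u$ and $u'$ to $\Omega H$. In these terms $b_\nu$ is a constant, and $\pi_!1=1$. So the two restrictions agree, and $\langle u,i_f(a)\rangle=1$.

Now set $W=f^{-1}(U_\varepsilon)$ and $W'=\pi^{-1}(W)$. The sections \eqref{eq:section} satisfy $s_{f'}^*e'_\nu=\pi^*s_f^*e_\nu$. We apply the Gysin map of the proper map $W'\to W$ to the identity $s_{f'}^*u'=0$, and obtain
\[0=\pi_!\Big(\sum_\nu b_\nu|_{W'}\cdot\pi^*s_f^*e_\nu\Big)=\sum_\nu\pi_!(b_\nu)|_W\cdot s_f^*e_\nu=s_f^*u.\]
Thus $u$ vanishes on $P_f^\varepsilon$, and $i_f(a)$ does not come from $H_d(P_f^\varepsilon)$.
\end{proof}

\begin{cor}\label{cor:compare}
Let $f\colon X\to H$ be admissible, and let $v\colon Y\to H$ be any map. Suppose that $f\circ\pi=v\circ\varphi$, where $\pi\colon X'\to X$ has odd degree and $\varphi\colon X'\to Y$ is arbitrary. Then $V(f)\subseteq V(v)$.
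\end{cor}
\begin{proof}
Combine Theorem \ref{thm:odd} with Lemma \ref{lem:formal}(1).
\end{proof}

\section{Word maps on compact groups}\label{sec:words}

\subsection{Admissibility}
Let $\widetilde G$ be the universal cover of $G(\RR)$. It is a compact group.

\begin{prop}\label{prop:test}
Suppose that one of \textup{(A)}, \textup{(B)}, \textup{(C)} holds. Then there exist a lift $\widetilde w\colon G(\RR)^m\to\widetilde G$ of the word map, and a homomorphism $j\colon\widetilde G\to H$, such that:
\begin{enumerate}
\item $j\circ\widetilde w$ and its pointwise inverse are admissible;
\item for some homogeneous $a\in R_{\widetilde G}$ of positive degree, $j_*a$ is not nilpotent.
\end{enumerate}
In cases \textup{(B)} and \textup{(C)}, the map $j$ can be taken to be the standard inclusion of $\widetilde G=G(\RR)$ in a larger special unitary group.
\end{prop}
\begin{proof}
Assume (A). By a theorem of Whitehead \cite{Whitehead}, the homotopy classes of maps from a finite complex of dimension $d$ to a connected Lie group form a nilpotent group of class at most $d$. The class of the word map is the value of $w$ on the classes of the $m$ projections $G(\RR)^m\to G(\RR)$. Hence the word map is null-homotopic, and it has a null-homotopic lift $\widetilde w$. Take $H=\widetilde G$ and $j=\id$. The two assertions follow from Lemma \ref{lem:admissible}(1) and Theorem \ref{thm:bott}.

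Assume (B) or (C). Embed $G(\RR)$ in $\SU(N')$ by its standard representation, and let $H=\SU(mN')$. Let $j_1,\ldots,j_m\colon G(\RR)\to H$ be the embeddings in the $m$ diagonal blocks, and put $j=j_1$. On the standard subgroup $\SU(2)=\Sp(1)$ of $G(\RR)$, the map $j$ is conjugate to the standard inclusion. So the image of $j_*$ contains $\beta$, which gives the second assertion.

The homomorphisms $j_i$ are conjugate under the connected group $\mathrm{U}(mN')$, hence homotopic, and their images commute with each other. Let $d_i$ be the exponent sum of the $i$-th variable in $w$. Then $j\circ w$ is homotopic to
\[(x_1,\ldots,x_m)\mapsto w\big(j_1(x_1),\ldots,j_m(x_m)\big)=j_1(x_1)^{d_1}\cdots j_m(x_m)^{d_m}.\]
In case (B) this map is constant. In case (C) it is a $\boxtimes$-product of maps $S^3\to H$ whose homotopy classes are divisible by $2$. In both cases it is admissible by Lemma \ref{lem:admissible}. The same argument applies to $w^{-1}$.
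\end{proof}

\subsection{Existence of realisable classes}
Write $f^{\boxtimes r}$ for the $\boxtimes$-product of $r$ copies of $f$.

\begin{prop}\label{prop:exhaust}
Let $f\colon X\to H$ be smooth, and suppose that it is a submersion at a point $x_0$ with $f(x_0)=1$. Then every $a\in R_H$ belongs to $V(f^{\boxtimes r})$ for some $r\geq1$.
\end{prop}
\begin{proof}
The class $a$ comes from the homology of a finite complex $Z$ mapping to $\Omega H$. We view this map as $\omega\colon Z\times[0,1]\to H$, with $\omega(z,0)=\omega(z,1)=1$. Let $\sigma\colon U\to X$ be a section of $f$ on a neighbourhood of $1$, with $\sigma(1)=x_0$. By compactness there is an $r$ such that
\[\omega(z,s)^{-1}\omega(z,s')\in U\qquad\text{whenever }|s-s'|\leq1/r.\]
For $s\in[0,1]$ put $s_i=\min(s,i/r)$, and define
\[\xi(z,s)=\Big(\sigma\big(\omega(z,s_{i-1})^{-1}\omega(z,s_i)\big)\Big)_{i=1,\ldots,r}\in X^r.\]
The product telescopes, so $f^{\boxtimes r}(\xi(z,s))=\omega(z,s)$. Therefore the maps
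\[Z\to P_{f^{\boxtimes r}},\qquad z\mapsto\Big(\xi(z,s),\ t\mapsto\omega\big(z,s+t(1-s)\big)\Big),\]
form a homotopy with parameter $s$. At $s=0$ we get the given map $Z\to\Omega H$ followed by an orbit map. At $s=1$ all the paths are constant, so the image lies in $P^\varepsilon_{f^{\boxtimes r}}$ for every $\varepsilon$.
\end{proof}

For the commutator and the class $\beta$, one factor is enough.

\begin{prop}\label{prop:beta}
Let $\mu\colon\SU(2)^2\to\SU(2)$ be the commutator map. Then $\beta\in V(\mu)$.
\end{prop}
\begin{proof}
The map $\mu$ is surjective. The cokernel of its differential at $(a,b)$ is isomorphic to the Lie algebra of the common centraliser of $a$ and $b$; see \cite[\S3.7]{Goldman}. In $\SU(2)$ this is zero when $a$ and $b$ do not commute. By Ehresmann's theorem, $\mu$ is thus a fibre bundle over $\SU(2)\setminus\{1\}$; compare \cite{Newstead}. Given $\varepsilon$, it has a section $\sigma$ over the closed $3$-ball $B=\SU(2)\setminus U_{\varepsilon/2}$.

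Let $P=P_{\id}$ be the path space of $\SU(2)$, and let $P|_B$ be its part over $B$. An orbit map $\Omega\SU(2)\to P|_B$ is a homotopy equivalence. The section $s_{\id}$ over the closure of $U_{\varepsilon/2}$ represents a generator of
\[\pi_3(P,P|_B)\simeq\pi_3(\SU(2),B)\simeq\ZZ.\]
Since $P$ is contractible, the sphere $s_{\id}|_{\partial B}$ generates $\pi_2(P|_B)$, and so it represents $\beta$. Finally, the equivariant map
\[P|_B\to P_\mu,\qquad(y,\gamma)\mapsto(\sigma(y),\gamma),\]
carries this sphere into $P_\mu^\varepsilon$.
\end{proof}

\section{Width over function fields}\label{sec:width}

For $c\in G(K)$, let $\lodd(c)$ be the minimum of the lengths of $c$ in the groups $G(L)$, where $L$ runs over the extensions of $K$ of odd degree. It is a lower bound for the length of $c$ in $G(K)$. Since $1$ is a value of $w$, an expression \eqref{eq:length} can always be padded to a longer one.

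\begin{lem}\label{lem:transc}
The number $\lodd(c)$ does not change under purely transcendental extensions of $K$.
\end{lem}
\begin{proof}
It is enough to consider $K(t)$. A solution of \eqref{eq:length} over an extension of $K(t)$ of odd degree spreads out to a finite \'etale cover, of odd degree, of a dense open subset of the affine line. As $K$ is infinite, this open subset has a $K$-point. The fibre above it contains a closed point of odd degree, at which we specialise the solution.
\end{proof}

\subsection{The generic product of commutators}
\begin{thm}\label{thm:generic}
Suppose that $G(\RR)$ is $\SU(N)$ or $\Sp(N)$, and let $w=[x,y]$. Let $\mu_g\colon G^{2g}\to G$ be the product of $g\geq1$ commutators, regarded as an element of $G(k(G^{2g}))$. Then $\lodd(\mu_g)=g$.
\end{thm}
\begin{proof}
Let $j\colon G(\RR)\to H$ be the inclusion in a special unitary group given by Proposition \ref{prop:test}. Set
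\[f_g=j\circ\mu_g=f_1^{\boxtimes g}\colon G(\RR)^{2g}\to H,\]
and let $f_0$ be the inclusion of the point $1$. These maps are admissible, by Proposition \ref{prop:test} and Lemma \ref{lem:admissible}. The space $V(f_g)$ contains $1$, and by Lemma \ref{lem:bound} there is a largest degree $\delta_g$ in which it is non-zero.

We restrict $f_1$ to $\SU(2)^2$, and apply Proposition \ref{prop:beta} together with parts 1 and 2 of Lemma \ref{lem:formal}. This gives $\beta\in V(f_1)$. By part 3 of the same lemma,
\[V(f_{g-1})\cdot\beta\subseteq V(f_g).\]
Since $R_H$ is a polynomial ring, it follows that
\begin{equation}\label{eq:growth}
\delta_g\geq\delta_{g-1}+2.
\end{equation}

Suppose that $\lodd(\mu_g)<g$. The inverse of a commutator is a commutator, so $\mu_g$ is a value of $\mu_{g-1}$ over an extension of odd degree. Lemma \ref{lem:resolution} and Corollary \ref{cor:compare} then yield $V(f_g)\subseteq V(f_{g-1})$. This contradicts \eqref{eq:growth}.
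\end{proof}

\begin{rmk}
If the generic point of $G$ were a product of $h$ commutators, then so would be all points of a dense open subset, and every $G(K)$ would have commutator width at most $2h$. Thus, for the groups in Theorem \ref{thm:generic}, the generic point is not a product of commutators at all. One can also see this from Lemma \ref{lem:resolution}. The map $\mu_h^*$ vanishes on $H^3(G(\RR))\neq0$, whereas $\pi^*$ is injective when $\pi$ has odd degree.
\end{rmk}

\subsection{General words}
\begin{thm}\label{thm:words}
Suppose that one of \textup{(A)}, \textup{(B)}, \textup{(C)} holds. Then there is a constant $C$ such that, for every $n$, the verbal subgroup of $G(K_n)$ contains an element $c$ with $\lodd(c)\geq\lfloor n/C\rfloor$. Consequently $w$ has infinite width in $G(K_\infty)$.
\end{thm}
\begin{proof}
Take $\widetilde w$, $j$ and $a$ as in Proposition \ref{prop:test}, and $\rho\colon\cV\to G^m$ as in Lemma \ref{lem:param}. The word map is dominant by \cite{Borel}, so $w\circ\rho$ is smooth on a dense open subset of $\cV$. Choose a real point $y$ of this subset, and let $Y$ be its connected component in $\cV(\RR)$. Consider the morphism
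\[c_1\colon\cV^2\to G,\qquad c_1(y_1,y_2)=w(\rho(y_1))\,w(\rho(y_2))^{-1}.\]
The same formula, with $\widetilde w$ in place of $w$, defines a lift $\widetilde c_1\colon Y^2\to\widetilde G$. This lift is a submersion at $(y,y)$, where it takes the value $1$. By Proposition \ref{prop:exhaust}, we have $a\in V(\widetilde c_1^{\,\boxtimes r})$ for some $r$.

For $s\geq1$, let $c\colon\cV^{2rs}\to G$ be the product of $rs$ copies of $c_1$ in independent variables. It is an element of the verbal subgroup of $G(k(\cV^{2rs}))$. The map
\[f=j\circ\widetilde c_1^{\,\boxtimes rs}\colon Y^{2rs}\to H\]
is admissible. Indeed, it is a $\boxtimes$-product of pullbacks of admissible maps, and the surjectivity of $H^*(P_f)\to H^*(\Omega H)$ is preserved by pullback. Moreover, Lemma \ref{lem:formal} gives
\begin{equation}\label{eq:power}
0\neq(j_*a)^s\in V(f).
\end{equation}

Let $h=\lodd(c)$. Over an extension of odd degree, $c$ is a value of a morphism $v\colon G^{mh}\to G$ which is a product of $h$ maps $w^{\pm1}$ in independent variables. Let $\widetilde v\colon G(\RR)^{mh}\to\widetilde G$ be the corresponding product of maps $\widetilde w^{\pm1}$. Lemma \ref{lem:resolution} provides $\pi\colon X'\to Y^{2rs}$ of odd degree and $\varphi\colon X'\to G(\RR)^{mh}$ with $c\circ\pi=v\circ\varphi$. As $X'$ is connected, two lifts of this map to $\widetilde G$ differ by a constant central element $z$. Hence
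\[f\circ\pi=v'\circ\varphi,\qquad\text{where }v'=j(z)\cdot(j\circ\widetilde v).\]
By Corollary \ref{cor:compare} and \eqref{eq:power}, the non-zero class $(j_*a)^s$ belongs to $V(v')$. The map $v'$ is admissible, so Lemma \ref{lem:bound} gives
\[s\leq s\deg a\leq mh\dim G.\]

The field $k(\cV^{2rs})$ is purely transcendental over $k$, of degree $2rs\dim\cV$. In view of Lemma \ref{lem:transc}, both assertions hold with $C=2rm\dim\cV\dim G$.
\end{proof}

\begin{rmk}[The parity condition]
Let $G(\RR)\simeq\SU(2)$, so that $G=\SL_1(D)$ for a quaternion algebra $D$. Suppose that some variable has odd exponent sum $d$ in $w$. Then all $d$-th powers are values of $w$. A semisimple element of $G(K)$ lies in a one-dimensional torus, so it has a $d$-th root over an extension of odd degree. Any other element is unipotent up to sign, and it is already a $d$-th power. Thus $\lodd\leq1$ on every $G(K)$. In other words, condition (C) describes exactly the non-trivial words for which $\lodd$ is unbounded on the verbal subgroups of $G$.
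\end{rmk}

\subsection{Non-real fields}
Although the argument uses real points, its conclusion extends to fields without orderings. We use the following theorem of Karpenko and Merkurjev, in the case of Pfister quadrics.

\begin{thm}[{\cite[Theorem 4.1]{KM}}]\label{thm:KM}
Let $Q$ be the projective quadric of an anisotropic Pfister form of dimension $2^s\geq4$ over a field $K$ of characteristic zero. Let $\cY$ be a complete $K$-variety all of whose closed points have even degree. If $\cY$ has a $K(Q)$-point, then $\dim\cY\geq2^{s-1}-1$.
\end{thm}

\begin{prop}\label{prop:nonreal}
Let $c\in G(K_n)$ satisfy $\lodd(c)>h$. Then there is a finitely generated extension $E$ of $K_n$, in which $-1$ is a sum of squares, such that $c$ has length greater than $h$ in $G(E)$.
\end{prop}
\begin{proof}
Choose $s\geq2$ with $2^{s-1}-1>mh\dim G$. The sum of $2^s$ squares is an anisotropic Pfister form over $K_n$. Let $Q$ be its quadric, and let $E=K_n(Q)$. In this field $-1$ is a sum of squares.

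Suppose that \eqref{eq:length} has a solution $\operatorname{Spec}E\to G^{mh}_{K_n}$, and let $\cY$ be a smooth projective model of the closure of its image. Then $\cY$ has an $E$-point, and $\dim\cY\leq mh\dim G$. A dense open subset of $\cY$ parametrises solutions of \eqref{eq:length}, so it has no closed point of odd degree. For a smooth variety, the greatest common divisor of the degrees of the closed points is the same as for any dense open subset \cite[Proposition 6.8]{GLL}. Hence all closed points of $\cY$ have even degree, which contradicts Theorem \ref{thm:KM}.
\end{proof}

\end{document}
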